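\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wind}{wind}
\newcommand{\sA}{\mathsf A}
\newcommand{\sP}{\mathsf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}

\title[A nonlinear spinor representation]{A nonlinear spinor representation:\\ proof of the Belov-Kanel--Kontsevich conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, over any field of characteristic zero, the group of polynomial symplectomorphisms of affine $2n$-space is canonically isomorphic to the automorphism group of the $n$-th Weyl algebra. The automorphism attached to a symplectomorphism is read off from a formal oscillatory kernel, as in the spinor representation. The main point is that the resulting series in $\hbar$ terminate. We deduce this from a theorem on symplectic neighbourhoods of embedded hypersurfaces over a non-archimedean field.
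\end{abstract}
\maketitle

\section{Introduction}

Khudaverdian and Voronov \cite{KV} obtain the spinor representation from kernels $e^{S/\hbar}$. Here $S$ is a quadratic function of the positions on one space and the momenta on another, and the kernel is characterized by an intertwining relation. They ask why there is no analogue for nonlinear canonical transformations, and point to the classical obstruction: no quantization map preserves Lie brackets. Belov-Kanel and Kontsevich \cite{BK} conjectured that for the \emph{group} of polynomial canonical transformations an analogue nevertheless exists. We prove their conjecture.

Let $k$ be a field of characteristic zero. Let $\sP_n(k)$ be the polynomial algebra in $\xi=(q_1,\dots,q_n,p_1,\dots,p_n)$ with $\{q_i,p_j\}=\delta_{ij}$, and let $\sA_n(k)$ be the Weyl algebra, with $[\hat q_i,\hat p_j]=\delta_{ij}$. In characteristic $\ell>0$ the Weyl algebra is Azumaya over its centre, which is the polynomial ring in the $\hat\xi_i^{\,\ell}$.

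For $g\in\Aut\sP_n(k)$ write $g_i=g(\xi_i)$. We call $\Phi\in\Aut\sA_n(k)$ a \emph{lift} of $g$ if both are defined over a finitely generated subring $\Lambda\subset k$ and, modulo every maximal ideal of $\Lambda$,
\begin{equation}\label{eq:lift}
\Phi(\hat\xi_i)^\ell=g_i^{(\ell)}(\hat\xi_1^{\,\ell},\dots,\hat\xi_{2n}^{\,\ell}).
\end{equation}
Here $\ell$ is the residue characteristic, and $g_i^{(\ell)}$ is $g_i$ with its coefficients raised to the $\ell$-th power. This is the canonical correspondence proposed in \cite{BK}. For linear $g$ it gives the action of the metaplectic group on operators.

\begin{mainthm}\label{thm:A}
For every $n$ and every field $k$ of characteristic zero, each $g\in\Aut\sP_n(k)$ has exactly one lift $\Phi_g$, and
\[
\Aut\sP_n(k)\longrightarrow\Aut\sA_n(k),\qquad g\longmapsto\Phi_g,
\]
is an isomorphism of groups. It satisfies $\deg\Phi_g(\hat\xi_i)=\deg g_i$, and it commutes with field extensions and with adding variables.
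\end{mainthm}

\subsection*{Previous work}
The case $n=1$ follows from the descriptions of both groups by Jung, Dixmier and Makar-Limanov; see \cite[\S1.1]{BK}. Reduction modulo $\ell$ was brought to this problem in \cite{Ts,BK}, and \cite{BK} proves the conjecture for the tame subgroups.

Kanel-Belov, Elishev and Yu outlined a proof by tame approximation in \cite{KEY1}, deferring a key lemma, and claim a proof in the preprint \cite{KEY2}. We have not verified that argument and use nothing from it. Recent work still refers to the statement as a conjecture \cite{LT}.

Dodd \cite{Do} derived a version for Morita autoequivalences from a general quantization theorem for Lagrangians. Kanel-Belov and Fedorov \cite{KF} have since given counterexamples to that general theorem. They also show that Long's noninvertible symplectic endomorphism of $\mathbb A^4$ has no lift. So a proof must use more than the identity $g^*\omega=\omega$.

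\subsection*{Method}
Write $g=(Q,P)$ and
\[
dS=P\,dQ+q\,dp,\qquad \Delta=\det(\p Q/\p q),\qquad \mathbf{dQ}=dQ_1\wedge\dots\wedge dQ_n .
\]
Thus $S(Q,p)$ is a generating function of the type used in \cite{KV}. We consider kernels $a\,\Delta^{-1/2}e^{S/\hbar}$ whose amplitude $a$ is \emph{admissible}: along the caustic $\Delta=0$ it has the poles produced by an oscillatory integral (\S\ref{sec:kernels}). Put $y=q_1$.

\begin{mainthm}\label{thm:B}
Let $k$ be algebraically closed and $g\in\Aut\sP_n(k)$. After a linear symplectic change of $(q,p)$ the following holds. If $d$ is the largest degree of a coefficient of $\mathbf{dQ}$, then $y^d$ occurs in $\Delta$. Moreover, there is an admissible amplitude $a=1+\sum_{j\ge1}\hbar^ja_j$ with $a_j\in k[q,p,\Delta^{-1}]$ and $\deg a_j\le-3j/2$.
\end{mainthm}

In \S\ref{sec:algebra} we deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:B}. To prove Theorem~\ref{thm:B} we read the degree as a non-archimedean norm. The difficulty is that many branches of the caustic can lie very close together. Theorem~\ref{thm:thick} shows that a hypersurface $p_1=\mathrm{const}$ can be moved, near such a cluster, far enough to simplify it. The maximum principle and an induction then give the estimate (\S\ref{sec:estimate}). The injectivity of $g$ is what makes this deformation possible.

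Theorems~\ref{thm:B} and~\ref{thm:thick}, and the resulting proof of Theorem~\ref{thm:A}, are new. The normalization of discs in \S\ref{sec:thick} is modelled on the string equations of the dispersionless KP hierarchy. The use of positivity of intersections there is modelled on Gromov's method of holomorphic curves.

\section{Formal kernels}\label{sec:kernels}

Let $L$ be a formal Lagrangian germ in $(Q,P)$-space, possibly depending on parameters. Let $q$ be coordinates on $L$, let $dS=P\,dQ$ on $L$, and assume $\Delta=\det(\p Q/\p q)\not\equiv0$. Choose a nondegenerate phase function $F(Q,\theta)$ generating $L$. Formal stationary phase gives
\[
\int c(Q,\theta,\hbar)\,e^{F/\hbar}\,d\theta=\mathrm{const}\cdot\hbar^{\dim\theta/2}\,a\,\Delta^{-1/2}e^{S/\hbar},
\qquad a\in\widehat{\cO}_L[\Delta^{-1}][[\hbar]].
\]
The series $a$ obtained from power series $c$ are called \emph{admissible}. We use the following standard facts \cite[Ch.~III]{Ho}, \cite[Ch.~19]{AGV}. They are formal, and hold over any algebraically closed field of characteristic zero.
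\begin{itemize}
\item[(F1)] Admissibility does not depend on $F$. It is unchanged by a change of the coordinates $Q$, and by adding to $P\,dQ$ a closed form in $Q$. A change of the coordinates $q$ multiplies amplitudes by the square root of its Jacobian. Admissible kernels are stable under $Q_i$ and $\hbar\,\p/\p Q_i$, and under the same operators in the parameters.
\item[(F2)] Near each point, some set of functions $(Q_i)_{i\notin I},(P_i)_{i\in I}$ is a coordinate system on $L$. Wherever it is, the admissible series form $U(\widehat\cO_L[[\hbar]])$, where $U=1+\sum_{j\ge1}\hbar^jU_j$. The $U_j$ are differential operators, of order at most $2j$ and with poles of order at most $3j$ along $\Delta=0$, given by universal formulas over $\mathbb Q$.
\end{itemize}

Let $R$ be a polynomial ring or a Tate algebra of functions on a family of Lagrangians, with $y$ one of the coordinates $q$. Suppose $\Delta$ is a unit times a monic polynomial in $y$, with integral coefficients in the Tate case. Then $R[\Delta^{-1}]$ is the direct sum of $R$ and the space of \emph{polar parts}, which are the fractions vanishing at $y=\infty$.

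\begin{lemma}\label{lem:T}
For each $a\in R$ there are unique polar parts $T_ja$ such that $a+\sum_{j\ge1}\hbar^jT_ja$ is admissible everywhere. The operators $T_j$ commute with specialization of parameters.
\end{lemma}
\begin{proof}
Suppose the terms of order less than $j$ have been found. On each Zariski open set of (F2), the next term exists and is unique modulo regular functions. Since $H^1(\Spec R,\cO)=0$, it exists globally and is unique modulo $R$.
\end{proof}

\section{Theorem B implies Theorem A}\label{sec:algebra}

\subsection*{Uniqueness}
In odd characteristic $\ell$, an automorphism $F$ of the Weyl algebra that is trivial on the centre is the identity \cite{BK}. Indeed, $\deg F(\hat\xi_i)^\ell=\ell\deg F(\hat\xi_i)$ shows that $F$ is affine, and $(c+\sum c_i\hat\xi_i)^\ell=c^\ell+\sum c_i^\ell\hat\xi_i^{\,\ell}$.

Hence in \eqref{eq:lift} each of $g,\Phi$ determines the other, and their degrees agree. Lifts compose, and linear maps have lifts. By Galois descent we may assume that $k$ is algebraically closed. We may also use the coordinates of Theorem~\ref{thm:B}.

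\subsection*{Construction}
Let $\sA_\hbar$ be the Weyl algebra over $k[\hbar]$, with $[\hat q_i,\hat p_j]=\hbar\delta_{ij}$. Let $\cV=k[q,p,\Delta^{-1}][[\hbar]]$. Regard $v\in\cV$ as the kernel $v\Delta^{-1/2}e^{S/\hbar}$ in the variables $(Q,p)$. Two mutually commuting sets of operators act on $\cV$:
\[
\hat q_i=\hbar\,\p/\p p_i,\quad \hat p_i=p_i;\qquad\qquad \hat Q_i=Q_i,\quad\hat P_i=\hbar\,\p/\p Q_i .
\]
Modulo $\hbar$ they are multiplication by $q_i,p_i,Q_i,P_i$.

Let $\cO$ be the space $\cV$ with the normal-ordered star product. It is the $\hbar$-completed localization of $\sA_\hbar$ at $\Delta$. The first set of operators makes $\cV$ a free $\cO$-module with generator $1$. Therefore
\[
\hat Q_i\cdot1=\Phi^\natural(\hat q_i)\cdot1,\qquad \hat P_i\cdot1=\Phi^\natural(\hat p_i)\cdot1
\]
defines a homomorphism $\Phi^\natural:\sA_\hbar\to\cO$, equal to $g$ modulo $\hbar$.

Say that $\sum\hbar^jc_j$ has \emph{weight $\le m$} if $\deg c_j\le m-3j/2$ for all $j$. The star product respects weights. By Cramer's rule and the first assertion of Theorem~\ref{thm:B}, the vector fields $\p/\p p_i$ at fixed $Q$ lower degrees. So $c\mapsto c\cdot1$ respects weights. It is the identity modulo $\hbar$, so its inverse respects weights too. Hence $\Phi^\natural(\hat\xi_i)$ has finite weight, and $a=\alpha\cdot1$ with $\alpha\in1+\hbar\cO$ of weight $\le0$.

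Put $\Phi=\alpha\Phi^\natural\alpha^{-1}$. We obtain the intertwining relations
\begin{equation}\label{eq:inter}
\hat Q_i\,a=\Phi(\hat q_i)\,a,\qquad\hat P_i\,a=\Phi(\hat p_i)\,a .
\end{equation}
By (F1) and (F2), the admissible series form a free module with generator $a$ over the $\hbar$-completion of $\sA_\hbar$. This module is stable under $\hat Q_i$ and $\hat P_i$. So each $\hbar$-coefficient of $\Phi(\hat\xi_i)$ is a polynomial. As the weight is finite, only finitely many coefficients are nonzero. Thus $\Phi$ is an endomorphism of $\sA_\hbar$.

\subsection*{Reduction modulo $\ell$}
Choose a finitely generated ring $\Lambda$ over which $g^{\pm1}$, $S$ and $\Phi$ are defined. Invert in it $2$ and the coefficient of $y^d$ in $\Delta$. Then $\cO$ and $\Phi^\natural$ are defined over $\Lambda$.

Both $\Phi$ and $\Phi^\natural$ extend to isomorphisms onto $\cO$ from the completed localization at $g^{-1}(\Delta)$, because they do so modulo $\hbar$. So $\vartheta=\Phi(\Phi^\natural)^{-1}$ is defined over $\Lambda$, although $\alpha$ need not be. Over $k$ it is conjugation by $\alpha$. Hence $\vartheta(\hat\xi_i)=\hat\xi_i+\epsilon_i$, where $\epsilon_i\in\hbar\cO$ has weight $\le1$.

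Reduce modulo a maximal ideal of $\Lambda$. A coordinate vector field $D$ in the variables $(Q,p)$ satisfies $D^\ell=0$, so $(\hbar D+DS)^\ell=(DS)^\ell$. The factor $\Delta^{-1/2}$ acts like $\Delta^{(\ell-1)/2}$ and does not affect this identity. So the $\ell$-th powers of our operators are multiplication by $q_i^\ell,p_i^\ell,Q_i^\ell,P_i^\ell$. This says that $\Phi^\natural$ satisfies \eqref{eq:lift}.

In particular $\hat\xi_i^{\,\ell}\in\Phi^\natural(\sA_\hbar)$, so $\vartheta(\hat\xi_i^{\,\ell})$ has polynomial coefficients. By Jacobson's formula,
\[
(\hat\xi_i+\epsilon_i)^\ell-\hat\xi_i^{\,\ell}
\]
is $\epsilon_i^\ell$ plus a sum of Lie monomials of length $\ell$, each involving $\epsilon_i$. It is therefore divisible by $\hbar^\ell$. It has weight $\le\ell$, so its coefficients have negative degree, and they vanish. Thus $\vartheta$ fixes each $\hat\xi_i^{\,\ell}$, and $\Phi$ satisfies \eqref{eq:lift}.

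Now put $\hbar=1$. Each reduction of $\Phi$ is an endomorphism of an Azumaya algebra that is bijective on the centre, hence an automorphism. Taking $\ell$-th powers shows that its inverse has degree at most $\deg g^{-1}$. So the linear equations $\Phi(c)=\hat\xi_i$, $\deg c\le\deg g^{-1}$, are solvable modulo every maximal ideal. They are then solvable over $k$. As $\sA_n(k)$ is simple, $\Phi$ is an automorphism, and it lifts $g$.

\subsection*{Surjectivity}
Let $Y$ be the scheme of finite type over $\mathbb Z$ parametrizing symplectomorphisms with $\deg g^{\pm1}\le m$. Apply the above at generic points and use noetherian induction. This gives finitely many locally closed $Y_i\subset Y$, each carrying a lift $\Phi_i$ of the universal symplectomorphism. They cover $Y$ outside finitely many primes.

Let $F\in\Aut\sA_n(\Lambda)$ have $\deg F^{\pm1}\le m$, where $\Lambda\subset k$ is smooth over $\mathbb Z$. Each reduction of $F$ acts on the centre by a symplectomorphism with the same degree bounds \cite[\S\S5--6]{BK}. This is the Frobenius twist of a point of $Y$. For large $\ell$ that point lies in some $Y_i$, and by uniqueness the reduction of $F$ equals $\Phi_i$ there.

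So the closed subschemes $\{F=\Phi_i\}\subset\Spec\Lambda\times Y_i$ together have dense image in $\Spec\Lambda$. By Chevalley's theorem one of the images contains the generic point. Hence $F$ is a lift. The remaining compatibilities follow from uniqueness. \qed

\section{Sheets, tubes and collars}

We use the basic theory of affinoid spaces \cite{BGR,Be}. From now on
\[
y=q_1,\quad p=p_1,\quad x=(q_2,\dots,q_n,p_2,\dots,p_n),\quad
\omega'=\sum_{i\ge2}dq_i\wedge dp_i,\quad \Omega=\sum_i dQ_i\wedge dP_i .
\]

\subsection*{Generic parameters}
Let $K$ be a complete algebraically closed non-archimedean field, of residue characteristic zero, with countable nontrivial value group. We enlarge $K$ when convenient. Let $E$ be the completed algebraic closure of $K(x)$ for the Gauss norm.

Call a derivation \emph{bounded} if $|\p c|\le|c|$ for all $c$. In residue characteristic zero, bounded derivations stay bounded on algebraic extensions. So the $\p_i=\p/\p x_i$ act boundedly on $E$. For $\delta$ in the open unit polydisc $V$ of dimension $2n-2$, define the \emph{shift}
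\[
c^\delta=\sum_\nu(\p^\nu c)\,\delta^\nu/\nu!\qquad(c\in E).
\]
Shifts by points of $V(E)$ form a group of automorphisms of $E$, and $|c^\delta-c|\le|\delta||c|$.

Let $u$ be an $E$-analytic function on a disc, an annulus, or a product $Y$ of these. Shifting its coefficients gives a function $u^\delta$ on $Y\times V$. \emph{Differential forms, injectivity and \'etaleness always refer to these maps on $Y\times V$.} For a disc centred at $c\in E$ we use the coordinate $y-c$.

At radii $|y|=r$, $|p|=b$, forms are normed by declaring $dy/r,\ dp/b,\ dx_i$ orthonormal. We write $|\cdot|_r$ for the Gauss norm, $O(c)$ for norm $\le c$, and $o(c)$ for norm $<c$. On an annulus these apply circle by circle. A bar denotes reduction after scaling to norm one. The winding number of a Laurent series on a circle is the exponent of its highest dominant term. ``Almost all'' means all but countably many.

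A \emph{sheet} is an injective immersion $H=(Q,P)$ on a closed disc in $y$, with $H^*\Omega=\omega'$. Thus it is an embedded hypersurface whose characteristics are the $y$-discs. A \emph{tube} is an injective map $\varphi=(Q,P)$ on $\{|y|\le r,\ |p|\le b\}$ with $\varphi^*\Omega=dy\wedge dp+\omega'$. Its restrictions to $p=\mathrm{const}\in K$ are sheets.

\begin{lemma}\label{lem:osc}
Let $c$ be a function on a connected strictly $E$-affinoid space, let $c_0$ be one of its values, and suppose $M=\sup|c-c_0|>0$. Then the completed residue field of some point has bounded derivations $\p_0,\p_1,\dots$, such that $\p_0$ is $E$-linear, $|\p_0c|=M$, and the other $\p_i$ extend those of $E$.
\end{lemma}
\begin{proof}
The reduction of the space is connected, so $\overline{c-c_0}$ is nonconstant on one of its components. Thus the image of $c-c_0$ contains the Gauss point of radius $M$. Take a rigid point of the fibre over it. Its field is finite over the completion of $E(c)$. Take $\p_0=(c-c_0)\,\p/\p c$, and let the $\p_i$ kill $c-c_0$.
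\end{proof}

\begin{lemma}\label{lem:res}
If $J_1,\dots,J_m$ in the Gauss completion of $E(y)$ have independent differentials, then the residue field of $K(J)$ has transcendence degree $m$ over that of $K$.
\end{lemma}
\begin{proof}
Approximate $J$ closely by $J'$ algebraic over $K(x,y)$. By Newton's method, a small shift in the variables $(y,x)$ takes $J'$ to $J$. So $K(J)\cong K(J')$ as valued fields. Now apply Abhyankar's inequality to both steps of $K\subset K(J')\subset K(J',x,y)$.
\end{proof}

\begin{lemma}\label{lem:darboux}
Let $u$ be analytic on $\{|y|\le r,\ |p|\le b\}$, where $rb<1$. Suppose
\[
u^*\Omega=\omega'+o(1),\qquad u^*\Omega^n=(1+o(1))(dy\wedge dp+\omega')^n .
\]
Suppose $u|_{p=0}$ is a sheet $H$, up to an automorphism of the disc and a shift $\delta(y)$. Then after a substitution $y\mapsto(1+o(1))y$ and a shift $\delta(y,p)$, we have $u^*\Omega=dy\wedge dp+\omega'$, and $u|_{p=0}$ is $H$ up to an automorphism of the disc.
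\end{lemma}
\begin{proof}
After a constant shift the form on $y=p=0$ is $\omega'$. On $y=0$ its kernel is spanned by $\p_p+\sum o(1/b)\p_i$. Integrating this field makes the form on $y=0$ equal to $\omega'$. Now flow from $y=0$ along the Hamiltonian field of $p$, which is $(1+o(1))\p_y+\sum o(1/r)\p_i$, and take time as the new $y$. Both differential equations are solved by contraction, since integration preserves norms in residue characteristic zero.
\end{proof}

\subsection*{Collars}
Let $H$ be a sheet, $G\in K[Q]$, and $f=G(Q)$. Consider a circle or annulus on which $f$ has no zeros, and which surrounds $N\ge1$ zeros. There we put $z=f^{1/N}$, scaling $G$ so that $|z|=|y|$. The Hamiltonian flow of $z$ is explicit and gives the \emph{collar}
\[
(y,\beta)\longmapsto(Q,\ P+\beta\,\p z/\p Q).
\]
It pulls $\Omega$ back to $dz\wedge d\beta+\omega'$. For $s<1$ consider the condition
\[
I_s(r):\qquad\text{the collar is injective on }\{|y|=r,\ |\beta|\le s/r\}.
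\]

\begin{lemma}\label{lem:collar}
Let $H$ be the sheet $p=0$ of a tube $\varphi$ on $\{|y|\le1,\ |p|\le b\}$, and let $s<\min(b,1)$. Suppose the reduction of $f\circ\varphi$ on $\{|y|\le1,\ |p|\le s\}$ is independent of $p$. Then $I_s(r)$ holds for all $r<1$ near $1$, around any centre $c$ whose residue disc contains a zero of $f$.
\end{lemma}
\begin{proof}
For $r$ near $1$ we have $z(y,p)=(1+o(1))z(y,0)$ on $\{|y-c|=r,\ |p|\le s/r\}$. Take also $r^2>s$. In time $|\beta|\le s/r$, the flow of $z$ changes $y-c$ by $o(r)$ and $x$ by $o(1)$. It changes $p$ by $(1+o(1))\beta$ times a constant unit. So the collar factors injectively through the tube.
\end{proof}

\section{The thickening theorem}\label{sec:thick}

\begin{theorem}\label{thm:thick}
Let $H$ be a sheet on a disc of radius greater than $1$, and let $s\in|K^\times|$, $s<1$. Let $f=G(Q)\not\equiv0$ have $N\ge1$ zeros in $|y|\le1$. Suppose $I_s(r)$ holds for almost all $r>1$ near $1$. Scale $y$ by a unit so that $z=(1+o(1))y$ there.

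Then there are $r_1>1$, $b>s$ and a tube $\varphi$ on $\{|y|\le r_1,\ |p|\le b\}$ such that:
\begin{enumerate}
\item its sheet $p=0$ is $H$, up to an automorphism of the disc preserving $|y|\le1$;
\item on $\{1<|y|\le r_1,\ |p|\le s\}$ we have $Q\circ\varphi=(Q\circ H)^\delta(\tilde y)$, with $\tilde y=(1+o(1))y$ and $\delta=o(1)$;
\item the reduction of $f\circ\varphi$ on $\{|y|\le1,\ |p|\le s\}$ is $y^N$ plus terms of degree at most $N-2$ in $y$.
\end{enumerate}
\end{theorem}

We construct an affinoid curve of discs with boundary in the collar. We show that these discs do not meet each other, and then that the curve is the whole disc $|p|\le b$.

\subsection*{Step 1. Self-intersections of the collar}
We may assume $G_1\neq0$, where $G_j=\p G/\p Q_j$. Where $G_1\ne0$, the flow lines of $G$ are the fibres of
\[
J=(Q_1,\dots,Q_n,\ G_1P_2-G_2P_1,\dots,G_1P_n-G_nP_1),
\]
and $h=P_1/G_1$ is the time along them. The flow is transverse to $H$ where $\p_yf\ne0$. So the components of $J$ have independent differentials on $H$.

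Apply Lemma~\ref{lem:res}, and restrict the place $y=\infty$ to the residue field of $K(J)$. We find $\Psi_1,\dots,\Psi_{2n-2}\in K(J)$ with $\Psi=\psi+o(1)$ on an annulus $1<|y|\le r_1$, where the $\psi_j\in E$ are units with algebraically independent reductions. The map $\delta\mapsto\psi^\delta-\psi$ is an isometric automorphism of $V$. Let $G_0\in K[J]$ be a common denominator of the $\Psi_j$, divisible by $G_1$. Shrink $r_1$ so that $sr_1<1$ and $fG_0$ has no zeros on the annulus.

By a small change of $y$ and a shift, reparametrize the annulus of $H$ as $v(z)$, with $f(v)=z^N$ and $\Psi(v)=\psi$. Write $\chi(z,\beta)$ for the collar in these coordinates.

If $\chi^\delta(z,\beta)=\chi^{\delta'}(z',\beta')$, then $\delta'=\delta$ and $z'=\zeta z$ with $\zeta^N=1$. Call $\zeta$ \emph{genuine} if $J(v(\zeta z))\equiv J(v(z))$. On almost all circles, including those of radius outside $|K^\times|$, only genuine $\zeta$ occur. For these the condition is
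\[
\beta=\zeta\beta'+\tau_\zeta^\delta(z),\qquad\text{where }\ \tau_\zeta=Nz^{N-1}\bigl(h(v(\zeta z))-h(v(z))\bigr).
\]

By hypothesis $|\tau_\zeta|_r>s/r$ for genuine $\zeta\ne1$ and almost all $r$. The function $\log|\tau_\zeta|_r$ is convex in $\log r$, with integer slopes. So after shrinking $r_1$ there are two possibilities: either $|\tau_\zeta|_r>s$ for all $r\in(1,r_1]$, or $\tau_\zeta$ is a constant of norm $s$ plus $o(s)$. The $\zeta$ of the second kind, together with $1$, form a group $\Gamma$. We shall prove that $\Gamma=1$.

Fix $r_1\in|K^\times|$ such that only genuine $\zeta$ occur on that circle and no $\tau_\zeta$ with $\zeta\neq1$ vanishes on it. Let $D=\{|y|\le r_1\}$. Fix $\rho\in(1,r_1)$ with $\rho\notin|K^\times|$. We treat two settings together.
\begin{itemize}
\item[(a)] Put $\Gamma_0=1$. Take any $b\in|K^\times|$ with $br_1<1$ and $b<|\tau_\zeta|_r$ for all genuine $\zeta\ne1$ and all $r\in[\rho,r_1]$.
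\item[(b)] Suppose $\Gamma\neq1$, and put $\Gamma_0=\Gamma$, $b=s$. Move the origin of $\beta$ by replacing $h(v(z))$ with its $\Gamma$-average. Then $\chi(\zeta z,\zeta^{-1}\beta)=\chi(z,\beta)$ for $\zeta\in\Gamma$. The sheet $H$ becomes a graph $\beta=\lambda_0+o(s)$, with $|\lambda_0|=s$.
\end{itemize}
In (a) put $\lambda_0=0$. In both settings choose $b^+>b$ with $b^+r_1<1$, such that $|\tau_\zeta|_r>b^+$ on $[\rho,r_1]$ for genuine $\zeta\notin\Gamma_0$. For some $\eta_1<1$ we have
\begin{equation}\label{eq:collarform}
\chi^*\Omega=\omega'+O(\eta_1),\qquad \chi^*\Omega^n=(1+o(1))(dz\wedge d\beta+\omega')^n
\end{equation}
on $\{\rho\le|z|\le r_1,\ |\beta|\le b^+\}$.

\subsection*{Step 2. Normalized discs}
Take $\eta\in(\eta_1,1)$ close to $1$. A \emph{normalized disc} is a holomorphic map $u:D\to\mathbb A^{2n}$ which on $\rho<|y|\le r_1$ has the form $u=\chi^{\delta(y)}(z(y),\beta(y))$, where
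\[
z-y,\quad \beta-\lambda,\quad \delta\quad\text{contain only negative powers of }y,
\]
and $|z-y|<|y|$, $|\delta|\le\eta$, $|\beta|_{r_1}\le b^+$, $|\lambda|\le b$. The constant $\lambda=\lambda(u)$ is its parameter.

Near the boundary, the hypersurface swept out by the shifts of $u$ is a graph $\beta=e_u^\delta(z)$. The series $e_u(z)-\lambda$ contains only negative powers of $z$.

\emph{There is an \'etale family $u_\lambda$ of normalized discs, for $\lambda$ near $\lambda_0$, with $u_{\lambda_0}$ injective.} In (a), take the \'etale map $H+p\nu(y)$, where $\Omega(\p_yH,\nu)=1$ and $p$ is small. On an annulus slightly larger than $\rho\le|y|\le r_1$, it factors through the collar by a map close to the identity. Substitute $y+c_1(y)$ for $y$ and $c_2(y)$ for $p$, and shift by $c_3(y)$, with the $c_i$ holomorphic. Prescribing the nonnegative powers in $z,\beta,\delta$ is then a contraction problem for the $c_i$. For $\lambda=0$ the solution is a reparametrization of $H$.

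In (b), argue in the same way with $\beta-\lambda_0$ in place of $\beta$. Instead of $H+p\nu$, use the injective \'etale family that Steps 3--4 produce in setting (a), for a smaller $\rho$ and for $b<s$ close to $s$.

In both settings, every normalized disc close to $u_{\lambda_0}$ lifts through the \'etale map used. So it belongs to this family.

\emph{The normalized discs form an affinoid space.} The function $f(u)=z^N$ is holomorphic, so it is a monic polynomial with roots in $|y|\le\rho$ and no term $y^{N-1}$. It determines $z$. The function $G_0(u)$ has a fixed number $M$ of zeros, all in $|y|\le\rho$. Let $R$ be their monic polynomial. Then $R\cdot(\Psi(u)-\psi)$ is a polynomial of degree less than $M$, and it determines $\delta$. Since $R\,h(u)$ is holomorphic, the negative part of $R\beta/z^{N-1}$ is determined by these data. Its remaining part is a polynomial of bounded degree.

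So $u$ is determined by finitely many bounded coefficients. As $r_1>\rho$, the bound on $\beta$ imposes only finitely many inequalities on them. All other conditions are analytic equations.

Let $C$ be the normalization of the irreducible component containing the family $u_\lambda$. It is a smooth connected affinoid curve. When we speak of its points, we enlarge $K$ so that $\rho$ lies in the value group. The curve $C$ itself is defined over the original field.

\subsection*{Step 3. The discs do not meet}
Fix $u'\in C(E)$ and $\eta'\in(\eta,1)$ in the value group. Let
\[
\mathcal I=\{(u,y,y',\delta)\in C\times D\times D\times\{|\delta|\le\eta'\}:\ u(y)=u'^{\,\delta}(y')\}.
\]
By \eqref{eq:collarform}, every disc $u$ in $C$ satisfies
\[
\Omega(\p u,\p'u)=\omega'(\p x,\p'x)+O(\eta)
\]
on $|y|=r_1$, and hence on $D$. Here $\p,\p'$ are $r_1\p_y$ or derivations as in Lemma~\ref{lem:osc}. Apply this to both sides of the equation of $\mathcal I$. We get $\omega'(\p_0\delta,\p_i(x+\delta))=O(\eta)$ for all $i$, so $|\p_0\delta|\le\eta$. By Lemma~\ref{lem:osc}, $\delta$ varies by at most $\eta$ on each connected component of $\mathcal I$.

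Discard the components on which $|\delta|=\eta'$. On the others $\sup|\delta|<\eta'$, and $y'$ satisfies a monic equation coming from $f$. So $\mathcal I$ is now finite over $C\times D$. It is cut out by $2n$ equations in dimension $2n+1$. By Step 1, over $|y|=r_1$ it is the disjoint union of the zero loci of
\[
\Theta_\zeta(u,y)=\bigl(e_u(z)-\zeta e_{u'}(\zeta z)\bigr)^{\delta(y)}\Big|_{z=z(y)}
=\beta(y)-\zeta e_{u'}^{\delta(y)}(\zeta z(y)),\qquad\zeta\in\Gamma_0 .
\]
Each $\Theta_\zeta$ is $\lambda(u)-\zeta\lambda(u')$ plus negative powers of $y$. In particular it is not identically zero.

Thus $\mathcal I$ is a curve, and it pushes forward to an effective divisor on $C\times D$. Locally on $C$ this divisor has an equation $\Xi$. The quotient $\Xi/\prod\Theta_\zeta$ is a unit on $|y|=r_1$, so its winding number is locally constant on $C$. As $C$ is connected, there is an integer $c(u')$ such that
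\begin{equation}\label{eq:count}
\#\,\mathcal I_u=c(u')+\sum_{\zeta\in\Gamma_0}\wind\Theta_\zeta(u,\cdot)
\end{equation}
whenever no $\Theta_\zeta(u,\cdot)$ is zero. Points are counted with multiplicity. The left side is nonnegative, and every winding number is nonpositive.

Suppose $c(u')=0$. If no $\Theta_\zeta(u,\cdot)$ is zero, then all terms of \eqref{eq:count} vanish. In particular $\lambda(u)\notin\Gamma_0\lambda(u')$. This gives two conclusions.
\begin{itemize}
\item[(D1)] If $\lambda(u)\notin\Gamma_0\lambda(u')$, the two hypersurfaces are disjoint. So $\Theta_\zeta$ has no zeros on $\rho<|y|\le r_1$, and there
\[
e_u(z)-\zeta e_{u'}(\zeta z)=(1+o(1))\bigl(\lambda(u)-\zeta\lambda(u')\bigr).
\]
\item[(D2)] If $\lambda(u)=\zeta\lambda(u')$ for exactly one $\zeta\in\Gamma_0$, then $u(y)=u'(\zeta y)$, and there are no other intersections.
\end{itemize}
To see (D2), note that $\Theta_\zeta(u,\cdot)$ must be zero. So a component of $\mathcal I$ is finite of degree one over $\{u\}\times D$. On it $y'-\zeta y$ and $\delta$ are holomorphic in $y$ and contain only negative powers, so they vanish. By (D1) every component of $\mathcal I$ lies over a point of $C$. It therefore reaches the boundary circle, and there are no further components.

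It remains to show that $c(u')=0$ always. First let $u'=u_{\lambda_0}$. This map is \emph{injective}, so the fibre of $\mathcal I$ over $u_{\lambda_0}$ is the diagonal. The initial family is \'etale and $\mathcal I$ is finite over $C\times D$, so the nearby fibres are empty. For these nearby discs each $\Theta_\zeta$ is dominated by its constant term, by the construction in Step 2. Hence $c(u_{\lambda_0})=0$, for every $\eta'$.

For any other $u'$, apply (D1) or (D2) to the pair $(u',u_{\lambda_0})$. Either $u'$ is a rotation of $u_{\lambda_0}$, or the conclusions of (D1) hold. These conclusions are symmetric in the two discs, so \eqref{eq:count} at $u=u_{\lambda_0}$ gives $c(u')=0$.

By (D2) the function $\lambda$ is generically injective on the smooth curve $C$. So it identifies $C$ with an affinoid domain in the disc $|\lambda|\le b$. By (D1) and \eqref{eq:collarform}, the Jacobian of the family $u_\lambda$ is $1+o(1)$ on $|y|=r_1$. It is holomorphic, so
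\begin{equation}\label{eq:jac}
u^*\Omega^n=(1+o(1))(dy\wedge d\lambda+\omega')^n\quad\text{on }D\times C .
\end{equation}

\subsection*{Step 4. The curve $C$ is the whole disc}
Otherwise $C$ has a boundary point in the disc. At that point, one of the inequalities of Step 2 other than $|\lambda|\le b$ is an equality \cite[\S2.5]{Be}.

It is not the bound on $\beta$, since (D1) with $u'=u_{\lambda_0}$ gives $|\beta|\le b$ for $|y|>\rho$. Nor is it the bound on $\delta$. Indeed, $\Omega(\p_0u,\p_iu)$ is holomorphic in $y$. Up to $O(\eta_1)$ it equals $\omega'(\p_0\delta,\p_i(x+\delta))$, which contains only negative powers. So $|\p_0\delta|\le\eta_1$. By Lemma~\ref{lem:osc}, applied to the Laurent coefficients, $\delta$ varies by at most $\eta_1$ on $C$.

Finally $G_0(u)=\mathrm{const}\cdot(1+o(1))z^M$, uniformly up to the radius $\rho$. So $R$ can have a root of norm $\rho$ only if $f(u)$ has one. We conclude that $f(u)$ has a root of norm $\rho$ at the boundary point.

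Since $\rho$ is outside the original value group, this point is a circle $\Sigma=\{|\mu|=t\}$. Here $\mu=\lambda-\lambda_1$, and $t$ is also outside that group. On $\Sigma$, every nonzero function defined over the original field has a single dominant monomial. Reduce at $|y|=\rho$, $|\mu|=t$. For some coprime integers $i>0$ and $j\ne0$ we get
\begin{equation}\label{eq:Z}
\bar z=yZ(w),\qquad w=y^{-i}\mu^j,\qquad Z(0)=1,\qquad Z\ne1 .
\end{equation}
Here $Z$ is a power series, and $\bar f=y^NZ^N$ is a polynomial in $y$ without a term $y^{N-1}$.

Let $W=\{|f(u)|\ge\rho^N\}\subset D\times\Sigma$. Let $\widetilde W$ be the component of its covering $z^N=f(u)$ that contains our branch. On $W$ the function $G_0(u)$ has no zeros. So $\delta$ and $\beta$ extend to $\widetilde W$, and $u=\chi^\delta(z,\beta)$ holds there.

The covering is trivial over $|y|>\rho$, so $\widetilde W$ has a single point over the Gauss point of radius $\rho$. At that point $|\beta|\le b$. Hence every deck transformation $\zeta$ of $\widetilde W$ is genuine and has $|\tau_\zeta|_\rho\le b$. The deck group therefore lies in $\Gamma_0$.

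If the deck group is trivial, then $\bar z$ is a rational function whose $N$-th power is $\bar f$. This forces $\bar z=y$, contradicting \eqref{eq:Z}. \emph{Step 4 is thus complete in setting} (a).

Suppose the deck group contains $\zeta\ne1$, so that we are in setting (b). Let $e_0(z)$ be the coefficient of $\mu^0$ in the Laurent expansion of $e_u$. It converges on $|z|=\rho$, because it can be computed on a nearby circle in $C$ where the roots of $f(u)$ have norm less than $\rho$. By (D1), $\tilde\beta=\beta-e_0^\delta(z)$ is $O(t)$. Applying $\zeta$ gives $|e_0(z)-\zeta e_0(\zeta z)|_\rho\le t$, and the constant term gives $|\lambda_1|\le t$.

So we may take $\lambda_1=0$ and $\mu=\lambda$. By (D2) the family over $\Sigma$ is $\Gamma$-invariant, and $e_0$ is equivariant. Write $\bar\beta=\lambda Z_1(w)$ for the reduction of $\tilde\beta$, so $Z_1(0)=1$. By \eqref{eq:collarform} and \eqref{eq:jac},
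\begin{equation}\label{eq:redsymp}
d\bar z\wedge d\bar\beta=dy\wedge d\lambda .
\end{equation}

The map $(y,\lambda)\mapsto(\bar z,\bar\beta)$ descends to a rational self-map of the torus $\mathbb G_m^2/\Gamma$. It is birational. Otherwise Hensel's lemma would lift two general points with the same image to an intersection excluded by Step 3.

Let $w^m$ be the least $\Gamma$-invariant power of $w$, and put $w'=\bar z^{-i}\bar\beta^{\,j}$. Our map sends $w^m$ to $w'^m$, and multiplies a complementary monomial by a function of $w$. So birationality means that $w'^m=w^m/(1-cw^m)$ for some $c$. With \eqref{eq:redsymp} this gives
\[
ZZ_1=1-cw^m,\qquad Z^{i+j}=(1-cw^m)^{j+1/m}.
\]

\emph{Case $i+j\neq0$.} Then $c\ne0$ and $Z=(1-cw^m)^\gamma$, where $\gamma=(j+1/m)/(i+j)$. Since $y^NZ^N$ is a polynomial,
\[
0<mi\gamma=\frac{i(mj+1)}{i+j}\le1 .
\]
For either sign of $j$ this forces $mi=1$. Then $\bar f$ has a term $y^{N-1}$, a contradiction.

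\emph{Case $i=1$, $j=-1$.} Here $\bar z\bar\beta=y\lambda-c$. We use the exactness of $P\,dQ$ on a disc. Fix $u\in\Sigma$ with $\lambda(u)\in K$. Choose $u'\in C$ over the original field, with $|\lambda(u')|>t$ so close to $t$ that $\varepsilon=|\lambda(u')|\rho$ satisfies $\varepsilon^2<t\rho$. Reparametrize $u$ and $u'$ by holomorphic shifts so that their $y$-discs are characteristics. This does not change $\bar z$ or $\bar\beta$.

On $\widetilde W\cap\{|z|=\rho\}$, the point $u(y)$ is obtained from a point $u'^{\,\delta}(y')$ by the flow of $z$ for a time $\beta'$, with $|z\beta'|\le\varepsilon$. The equations $\Omega(\p_yu,\p_iu)=0$ give $d\delta=O(\varepsilon)$ along this curve. So $\delta=\delta_0+O(\varepsilon)$ with $\delta_0$ constant.

On the hypersurface $u'$, the form $P\,dQ$ is an exact form plus an integral one-form in $\delta$ alone. Along our curve the latter is exact up to $O(\varepsilon^2)$. Hence $\beta'dz$ is exact up to $O(\varepsilon^2)$. Up to the same error, $(\beta'-\tilde\beta)\,dz$ is a form in $z$ alone. Such a form is exact modulo a multiple of $dz/z$.

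Reducing, we find that $(y\lambda-c')\,d\bar f/\bar f$ has no residues, for some constant $c'$. So $\bar f$ has only one root. As it has no term $y^{N-1}$, we get $\bar f=y^N$, contradicting \eqref{eq:Z}.

\subsection*{Step 5. Conclusion}
In setting (b) we now have a family on $D\times\{|\lambda|\le s\}$. It is \'etale by \eqref{eq:jac}, and by (D2) it is invariant under $(y,\lambda)\mapsto(\zeta y,\zeta^{-1}\lambda)$ for $\zeta\in\Gamma$. This is impossible at the origin. Hence $\Gamma=1$.

So in setting (a) we can take $b>s$, for every $\rho$. The family $u_\lambda$ is injective by Step 3. The families for different $\rho$ agree near $\lambda=0$, hence wherever both are defined. Letting $\rho\to1$, we see that for $|\lambda|\le s$ the boundary representation holds on $1<|y|\le r_1$. Put $p=\lambda$ and apply Lemma~\ref{lem:darboux}. The result is a tube with properties (1)--(3). \qed

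\section{The estimate}\label{sec:estimate}

Fixing $p_2,\dots,p_n$ foliates a sheet into Lagrangians with coordinates $(y,q_2,\dots,q_n)$. So on any closed subdisc $D$ we have the operators $T_j$ of Lemma~\ref{lem:T}. We say that the sheet is \emph{$s$-bounded on $D$} if
\[
|T_ja|_D\le s^{-j}|a|_D\qquad\text{for all }a\in\cO(D)\text{ and }j\ge1,
\]
where $|\cdot|_D$ is the Gauss norm. It is enough that each $a$ be the leading term of some admissible series with these bounds, since one can then subtract the regular parts order by order. So the notion does not depend on the coordinate $y$.

\begin{lemma}\label{lem:glue}
Let $D_i\subset D$ be disjoint closed discs containing all zeros of $\Delta$ in $D$. If the sheet is $s$-bounded on each $D_i$, then it is $s$-bounded on $D$.
\end{lemma}
\begin{proof}
Write $T=\sum_{j\ge1}\hbar^jT_j$, and let $a^{(i)}$ be the part of $Ta$ with poles in $D_i$. Then $a^{(i)}=T^{D_i}\bigl(a+\sum_{l\ne i}a^{(l)}\bigr)$. Outside $D_l$, a polar part with poles in $D_l$ is bounded by its Gauss norm on $D_l$. Now use induction on the power of $\hbar$.
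\end{proof}

Let $(Q,P)$ be a bounded analytic map on an open unit polydisc. A \emph{cell} for it is a map $(t,\pi)$ to $\mathbb A^{2n}$, given by integral power series without constant terms, such that $Q$ is an \'etale function of $t$ and $P\,dQ-\pi\,dt$ is a closed form in $t$. Call a form \emph{unimodular} if it is a constant multiple of an integral form with a unit coefficient.

\begin{lemma}\label{lem:cell}
\begin{enumerate}
\item If the pullback of $\Omega$ is integral and $\mathbf{dQ}$ is unimodular, there is a cell with $t$ submersive in reduction. It is unique up to an integral automorphism.
\item Suppose an open subdisc of a sheet, scaled to radius one, has a cell which is an immersion in reduction. Suppose also that $|\det(\p t/\p q)|_r\to1$ as $r\to1$. Then for every $s<1$ the sheet is $s$-bounded on $|y|\le r$, for all $r$ near $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
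(1) The valuation ring contains $\mathbb Q$, so the formal Frobenius theorem gives integral coordinates $(t,v)$ with $Q=Q(t)$. Write $P\,dQ=\pi\,dt$. Since $dt\wedge d\pi$ is integral, so are $\p_v\pi$ and the differential of $\pi(t,0)\,dt$. By the Poincar\'e lemma, $\pi\,dt$ becomes integral after subtracting a closed form in $t$. The only freedom is an integral change of $t$ and the addition of an integral closed form.

(2) By (F1) we may compute in the coordinates $(t,\pi)$. Choose the mixed coordinates of (F2) so that they remain coordinates in reduction. Then $U_j$ has integral coefficients, apart from the denominator $\det(\p t/\p q)^{3j}$. Its order is at most $2j$. So its norm at radius $r$ is at most $s^{-j}$ when $r$ is near $1$.
\end{proof}

On a sheet write
\[
\mathbf{dQ}=dy\wedge A+B,
\]
where $A$ and $B$ involve only the $dx_i$. Then $\Delta$ is the value of $A$ on the Lagrangian plane of $q_2,\dots,q_n$. From $\mathbf{dQ}\wedge\Omega=0$ we get $A\wedge\omega'=0$, and such primitive forms are detected by Lagrangian planes. So after a general linear symplectic change of $x$ over $\mathbb Q$, the function $\Delta$ has the same norm and slopes as $A$ at any finitely many given radii. We call this a \emph{general polarization}.

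Call a tube on $\{|y|\le1,\ |p|\le1\}$ \emph{transverse} if $|A|=|\mathbf{dQ}|$, where the right side includes the terms with $dp$. Its \emph{generic sheet} is $p=p_0$, where $p_0$ is a new variable of Gauss norm one, adjoined to $K$.

\begin{proposition}\label{prop:main}
Let $\varphi$ be a transverse tube and $s<1$. For a general polarization, its generic sheet $H$ is $s$-bounded on $|y|\le1$.
\end{proposition}
\begin{proof}
Regard the coefficients of $\overline{\mathbf{dQ}}$ as polynomials in $y$. We use induction on the largest multiplicity $\kappa(\varphi)$ of a common root, for all ground fields at once. By Lemma~\ref{lem:glue} we may treat separately each residue disc containing zeros of $\Delta$.

If $\overline{\mathbf{dQ}}$ does not vanish at the corresponding point, apply Lemma~\ref{lem:cell}(1) to the residue polydisc of the tube. The cell is symplectic, so its restriction to $H$ is an immersion in reduction. Lemma~\ref{lem:cell}(2) applies. This settles the case $\kappa(\varphi)=0$.

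Now let $\overline{\mathbf{dQ}}$ vanish there to order $\kappa\ge1$. It suffices to prove $s^2$-boundedness, for $s\in|K^\times|$ arbitrarily close to $1$, on a subdisc containing the zeros of $\Delta$.

\smallskip\noindent\emph{Choice of a subdisc.}
Centre $y$ at the root and write $\overline{\mathbf{dQ}}=y^\kappa\Upsilon$. This form is closed, so $dy\wedge\Upsilon=0$ on $y=0$. The kernel of $\Upsilon$ there is Lagrangian and tangent to the divisor $y=0$. So it contains the characteristic direction of that divisor, on which $dp\ne0$. It follows that on $H$ the reduction of $A$ has order exactly $\kappa$, and that of $B$ has order greater than $\kappa$.

Let $\Delta_0$ be the value of $\Delta$ for one fixed general polarization, and move the centre to one of its $\kappa$ zeros. For $r<1$ near $1$ we have
\begin{equation}\label{eq:star}
\Delta_0\text{ has $\kappa$ zeros in }|y|\le r,\qquad |A|_r=|\Delta_0|_r,\qquad |B|_r\le r|\Delta_0|_r .
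\end{equation}
Let $r_0$ be the infimum of the $r$ such that \eqref{eq:star} holds on $[r,1)$. If this infimum is $0$, let $r_0$ instead be a very small positive number, depending on $s$.

Apply Lemma~\ref{lem:res} to $Q$ at radius $r_0$. It gives $t_1,\dots,t_n\in K(Q)$ with independent reductions. The form $dt_1\wedge\dots\wedge dt_n$ is a multiple of $\mathbf{dQ}$, so by \eqref{eq:star} its reduction involves $dy$. Hence some nonzero polynomial $f=G(Q)$ has a zero in $|y|\le r_0$.

By transversality $\p_pf=\sum c_i\,\p f/\p q_i$ on the tube, where the $c_i$ and their Taylor coefficients at $p_0$ have Gauss norm at most $1$. So the Taylor coefficients of $f$ in $p-p_0$ are bounded by the norm of $f$ on $H$. By Lemma~\ref{lem:collar}, $I_s(r)$ holds for $r$ near $1$. Let $r_*\ge r_0$ be least such that $I_s(r)$ holds for almost all $r\in(r_*,1)$.

\smallskip\noindent\emph{Thickening.}
Rescale $y$ so that $r_*$ becomes $1$. Theorem~\ref{thm:thick} gives a tube $\varphi'$. By its property (2), for $|y|=r>1$ and $|p|\le s$, the form $\mathbf{dQ}$ on $\varphi'$ differs from that on $H$ by $o(r|\Delta_0|_r)$. So on $\{|y|\le1,\ |p|\le s\}$ we have
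\begin{equation}\label{eq:norm}
|\mathbf{dQ}|=|\Delta_0|_1 .
\end{equation}
Moreover $\Delta_0$ is there a unit times an integral monic polynomial of degree $\kappa$ in $y$. The same holds for $\Delta$ in a general polarization.

Choose $\sigma\in K$ with $|\sigma|=s$. Take $E$ as a new ground field, with new generic variables $x'$, and define
\[
\varphi''(y,p)=\bigl((Q,P/\sigma)\circ\varphi'\bigr)^{\sqrt\sigma\,x'}(y,\sigma p).
\]
This is a tube on the unit bidisc. In it $B$ is smaller than $A$. The Hamiltonian field of $f$ annihilates $\mathbf{dQ}$, and its reduction is $\bar f_y\p_p-\bar f_p\p_y$. Therefore $\varphi''$ is transverse, and
\begin{equation}\label{eq:reddQ}
\overline{\mathbf{dQ}}=\bigl(dy+(\bar f_p/\bar f_y)\,dp\bigr)\wedge\bar A .
\end{equation}
In particular $\kappa(\varphi'')\le\kappa$.

Suppose $\kappa(\varphi'')<\kappa$. By induction the generic sheet of $\varphi''$ is $s$-bounded. The rescaling replaces $\hbar$ by $\hbar/\sigma$, so on $\varphi'$ we have $|T_ja|\le s^{-2j}|a|$ at the Gauss point of $|p|\le s$. The polar part $T_ja$ is analytic in $p$ on that disc. By the maximum principle the same bound holds at $p=0$. So $H$ is $s^2$-bounded on the disc of radius $r_*$, as required.

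\smallskip\noindent\emph{The case $\kappa(\varphi'')=\kappa$.}
Now $\bar\Delta_0$ is the $\kappa$-th power of a linear factor, and it divides every coefficient of \eqref{eq:reddQ}. So $\bar f_p/\bar f_y$ is a polynomial in $y$. By property (3) of Theorem~\ref{thm:thick} it is zero. Lemma~\ref{lem:collar} then gives $I_s(r)$ just below $r_*$. Hence $r_*=r_0$.

Suppose the infimum defining $r_0$ was $0$. Then $\mathbf{dQ}$ vanishes on $H$ at $y=0$. In the ambient space $\mathbf{dQ}\ne0$. So at that point it has a fixed nonzero value on a normal vector together with $n-1$ vectors tangent to $H$. In the original scale this bounds the left side of \eqref{eq:norm} below by $\mathrm{const}\cdot(s/r_0)\,r_0$. The right side is $\mathrm{const}\cdot r_0^{\kappa+1}$. This is impossible if $r_0$ was chosen small enough.

So $r_0$ is the true infimum, and it does not depend on $s$. Setting $p=0$, we see that $\bar\Delta_0=y^\kappa$ divides $\bar A$. So the first two conditions of \eqref{eq:star} persist below $r_0$, and the third must fail. This means that $B$ has full norm and its reduction has order at most $\kappa$. Since $\p_yB=d_xA$, that order is $0$.

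By \eqref{eq:norm}, $\mathbf{dQ}$ is now unimodular on $\{|y|<1,\ |p|<s\}\times V$ in $\varphi'$, and so is its restriction to $H$. Lemma~\ref{lem:cell}(1) gives a cell for this polydisc, which restricts to the cell of $H$. In the coordinates $(y,p/\sigma,\delta)$ its Jacobian has norm $s$. So the differential of the cell of $H$ at the origin has a maximal minor of norm at least $s$.

The cell of $H$ does not depend on $s$. If the present case occurs for $s$ arbitrarily close to $1$, that cell is an immersion in reduction, and Lemma~\ref{lem:cell}(2) gives the required bound. Otherwise the previous case applies for all $s$ near $1$.

For a given $s$ we have imposed only finitely many open conditions on the polarization. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Upsilon$ be the part of $\mathbf{dQ}$ whose coefficients are homogeneous of the top degree $d$. It is closed and decomposable, with Lagrangian kernel where it is nonzero. Its contraction with the Euler field is nonzero, since the differential of that contraction is $(d+n)\Upsilon$. So there is a vector $v\notin\ker\Upsilon(v)$.

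Choose linear Darboux coordinates with $v=\p_y$. Then $\ker\Upsilon(v)$ is not contained in $v^\perp=\ker dp$, so the degree $d$ part of $A$ does not vanish at $v$. Hence, for a general polarization, $y^d$ occurs in $\Delta$. Put $a_j=T_j1$.

Let $K$ be the completed algebraic closure of $k((\varpi))$, and put
\[
\varphi(y,p,x)=(Q,\varpi^2P)(y/\varpi,\,p/\varpi,\,x/\varpi).
\]
Since $g$ is injective, $\varphi$ is a tube on the unit bidisc. It is transverse by the choice of coordinates. The rescaling replaces $\hbar$ by $\varpi^2\hbar$. So $T_j1$ for $\varphi$ is $\varpi^{-2j}a_j(\cdot/\varpi)$, whose Gauss norm is $|\varpi|^{-2j-\deg a_j}$.

Apply Proposition~\ref{prop:main} with $s=|\varpi|^{1/2}$. For a general polarization this norm is at most $|\varpi|^{-j/2}$. Therefore $\deg a_j\le-3j/2$.
\end{proof}

\begin{thebibliography}{KEY2}
\bibitem[AGV]{AGV} V.~I. Arnold, S.~M. Gusein-Zade, A.~N. Varchenko, \emph{Singularities of differentiable maps}, Vol.~I, Birkh\"auser, 1985.
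\bibitem[BK]{BK} A. Belov-Kanel, M. Kontsevich, \emph{Automorphisms of the Weyl algebra}, Lett. Math. Phys. \textbf{74} (2005), 181--199.
\bibitem[Be]{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[Do]{Do} C. Dodd, \emph{The $p$-cycle of holonomic $\mathcal D$-modules and quantization of exact algebraic Lagrangians}, arXiv:1510.05734.
\bibitem[H\"o]{Ho} L. H\"ormander, \emph{Fourier integral operators I}, Acta Math. \textbf{127} (1971), 79--183.
\bibitem[KEY1]{KEY1} A. Kanel-Belov, A. Elishev, J.-T. Yu, \emph{Automorphisms of Weyl algebra and a conjecture of Kontsevich}, arXiv:1802.01225.
\bibitem[KEY2]{KEY2} A. Kanel-Belov, A. Elishev, J.-T. Yu, \emph{Augmented polynomial symplectomorphisms and quantization}, arXiv:1812.02859.
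\bibitem[KF]{KF} A. Kanel-Belov, T. Fedorov, \emph{The generalized Dixmier conjecture and the two-dimensional Jacobian conjecture}, arXiv:2610.33919.
\bibitem[KV]{KV} H. Khudaverdian, Th. Voronov, \emph{Thick morphisms of supermanifolds, quantum mechanics, and spinor representation}, arXiv:1909.00290.
\bibitem[LT]{LT} N. Lauritzen, J.~F. Thomsen, \emph{Hochschild cohomology and lifts of endomorphisms}, arXiv:2604.16636.
\bibitem[Ts]{Ts} Y. Tsuchimoto, \emph{Endomorphisms of Weyl algebra and $p$-curvatures}, Osaka J. Math. \textbf{42} (2005), 435--452.
\end{thebibliography}
\end{document}
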